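\documentclass[12pt]{amsart}

\usepackage[letterpaper,left=1in,right=1in,top=0.8in,bottom=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture (Hooper \cite{Hooper}; see also \cite{LNZ})}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}

\numberwithin{equation}{section}
\hypersetup{hidelinks}

\title{On the classification of lattice triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E35, 30F60}
\keywords{Veech surfaces, lattice triangles, Teichm\"uller curves, variation of Hodge structure}

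\begin{document}

\begin{abstract}
A rational triangle is a \emph{lattice triangle} if its unfolding is a Veech surface. We prove Hooper's conjecture that the only obtuse lattice triangles are the two known infinite families and the triangle with angles $(\pi/12,\pi/3,7\pi/12)$. Together with the work of Kenyon--Smillie and Puchta, this solves the lattice triangle problem. In particular, the proportion of lattice triangles among obtuse triangles with denominator $n$, previously known to be at most $n^{-1+o(1)}$, has exact order $n^{-2}$. The main new tool is an explicit higher-order form of the Mirzakhani--Wright rank obstruction. The proof requires no computer calculation.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Billiards in a triangle $T$ whose angles are rational multiples of $\pi$ can be studied on a compact translation surface $(X_T,\omega)$, the \emph{unfolding} of $T$, which is glued from reflected copies of $T$. One calls $T$ a \emph{lattice triangle} if $X_T$ is a \emph{Veech surface}, meaning that the derivatives of its affine automorphisms form a lattice in $\SL_2(\R)$. Veech \cite{Veech} showed that such billiards have optimal dynamics, and he found infinitely many examples. The \emph{lattice triangle problem} asks for all of them.

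We write $T=(p,q,r)$ for the triangle with angles
\[
\Big(\frac{p\pi}{n},\frac{q\pi}{n},\frac{r\pi}{n}\Big),\qquad p+q+r=n,\quad \gcd(p,q,r)=1.
\]
Kenyon and Smillie \cite{KS} and Puchta \cite{Puchta} determined the acute, right, and isosceles lattice triangles. The known obtuse examples are
\begin{equation}\label{eqn:list}
(1,1,n-2)\quad(n\ge5),\qquad (1,2,n-3)\quad(n\ge 8\text{ even}),\qquad (1,4,7).
\end{equation}
They are due, respectively, to Veech \cite{Veech}, to Vorobets \cite{Vorobets} and Ward \cite{Ward}, and to Hooper \cite{Hooper}.

\begin{conjecture}
Every obtuse lattice triangle appears in \eqref{eqn:list}.
\end{conjecture}

Most of the progress on this conjecture rests on an obstruction of Mirzakhani and Wright \cite{MW}, which builds on work of McMullen \cite{McM03} and M\"oller \cite{Mo1}. Larsen, Norton, and Zykoski \cite{LNZ} expressed it in terms of modular arithmetic. With computer assistance, they proved the conjecture when the obtuse angle is at least $3\pi/4$, and reduced it to a few one-parameter families when the angle exceeds $2\pi/3$. They also showed that the obstruction misses further infinite families in the remaining ``hard window'' $(\pi/2,2\pi/3]$. Delecroix and R\"uth \cite{DR} determined the orbit closures for $n\le58$ by computer.

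The best bound for the whole obtuse range is due to Angdinata, Chen, Ono, Thorner, Zhang, and Zhang \cite{Paucity}. In their notation, $\mathcal H_n$ is the set of ordered pairs $(p,q)$ of positive integers with $p+q<n/2$ and $\gcd(p,q,n)=1$, and $\mathcal L_n\subseteq\mathcal H_n$ consists of the pairs for which $(p,q,n-p-q)$ is a lattice triangle. They proved that $\#\mathcal H_n\asymp n^2$ and that
\[
\#\mathcal L_n/\#\mathcal H_n\ll_\varepsilon n^{-1+\varepsilon}.
\]
This leaves up to $n^{1+o(1)}$ undecided triangles for each $n$. We decide all of them.

\begin{theorem}\label{thm:main}
An obtuse rational triangle is a lattice triangle if and only if, up to the order of its angles, it appears in \eqref{eqn:list}.
\end{theorem}

In particular, the hard window contains exactly four lattice triangles: $(1,1,3)$, $(1,1,4)$, $(1,2,5)$, and $(1,4,7)$. Counting the entries of \eqref{eqn:list} gives the sharp form of the theorem of \cite{Paucity}.

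\begin{corollary}
If $n\ge5$, then
\[
\#\mathcal L_n=\begin{cases}1&\text{if $n$ is odd or $n=6$},\\ 5&\text{if $n=12$},\\ 3&\text{otherwise}.\end{cases}
\]
Hence $\#\mathcal L_n/\#\mathcal H_n\asymp n^{-2}$.
\end{corollary}

Combining Theorem~\ref{thm:main} with \cite{KS,Puchta}, we obtain the solution of the lattice triangle problem.

\begin{corollary}
The rational lattice triangles are the isosceles triangles with apex angle $\pi/N$ for $N\ge3$, the right triangles with an angle $\pi/N$ for $N\ge4$, the acute triangles $(2,3,4)$, $(3,4,5)$, and $(3,5,7)$, and the obtuse triangles \eqref{eqn:list}.
\end{corollary}

The Mirzakhani--Wright obstruction comes from the first derivative of the period matrix along the Teichm\"uller disk of $X_T$. To use it, one must find a unit modulo $n$ that satisfies two inequalities at once, which is delicate. We show that the higher derivatives also give explicit obstructions (Proposition~\ref{prop:higher}). With the second derivative, a unit satisfying a single inequality suffices, and such units are easy to write down. A borderline case is handled by M\"oller's torsion theorem \cite{Mo2}, which McMullen \cite{McM06} used earlier in the classification of Teichm\"uller curves in genus two. After these steps and two applications of the third derivative, only triangles with $p\in\{1,2,4\}$ and $p\mid n$ remain. For almost all of these we exhibit parallel cylinders with incommensurable moduli, as was done for particular families in \cite{Ward} and \cite[\S10]{LNZ}. We do not use the classification results of \cite{DR,LNZ}.

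\section{Number-theoretic form of a higher-order rank obstruction}\label{sec:obstruction}

From now on, $T=(p,q,r)$ is an obtuse \emph{lattice} triangle with $p\le q<n/2<r$. In this section we state the constraints that the lattice property imposes on $(p,q,r)$. The two propositions are proved in Section~\ref{sec:proofs}.

Number the vertices $1,2,3$, and put $(p_1,p_2,p_3)=(p,q,r)$. Write $[x]_n\in\{0,\dots,n-1\}$ for the residue of $x$ modulo $n$. For $a\in\Z/n\Z$ and $h\in\{1,2,3\}$, define
\[
x_h(a)=[ap_h]_n,\qquad w_h=[2p_h]_n,\qquad \nu_h=p_h-w_h.
\]
Thus
\[
(w_1,w_2,w_3)=(2p,\,2q,\,2r-n),\qquad (\nu_1,\nu_2,\nu_3)=(-p,\,-q,\,p+q).
\]
The $w_h$ are positive with sum $n$, and the $\nu_h$ are nonzero with sum $0$. We write $x_h$ for $x_h(a)$ when $a$ is understood. Let
\[
\Phi=\{a\in\Z/n\Z\colon x_1,x_2,x_3>0\ \text{ and }\ x_1+x_2+x_3=n\}.
\]
At most one of $a$ and $-a$ lies in $\Phi$, and exactly one does if $a$ is a unit.

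\begin{proposition}\label{prop:higher}
Let $a\in\Phi$, and let $i\ne j$ be two vertices. For $\kappa\ge0$, put
\[
A_\kappa=x_i-\kappa w_i,\qquad B_\kappa=x_j-\kappa w_j,
\]
and put $z_i=0$ and $z_j=1$. There are polynomials $f_0=1,f_1,f_2,\dots\in\C[z]$ with the following properties.
\begin{enumerate}
\item If $h\in\{i,j\}$, $K\ge1$, and $y=Kw_h-x_h$ is positive, then
\begin{equation}\label{eqn:residue}
\sum_{\kappa=0}^{K}\binom{y/p_h}{K-\kappa}\Big(\frac{p_h}{\nu_h}\Big)^{K-\kappa}f_\kappa(z_h)=0.
\end{equation}
\item If $\kappa\ge1$ and $A_\kappa,B_\kappa\ge0$, then $f_\kappa=0$.
\item Let $\kappa\ge1$ be such that $n\nmid A_\kappa$ and $n\nmid B_\kappa$, and put $b=2\kappa-a\in\Z/n\Z$. Suppose that $b\notin\Phi$, or that $a\ne b$ and at least one of $a,b$ is a unit. If $A_\kappa+B_\kappa>0$, then $f_\kappa=0$. If $-n<A_\kappa+B_\kappa\le0$, then $f_\kappa$ is a constant multiple of $A_\kappa(1-z)-B_\kappa z$.
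\end{enumerate}
\end{proposition}

The second proposition is the one that uses the torsion theorem.

\begin{proposition}\label{prop:torsion}
\textup{(1)} If $a\in\Phi$ is a unit, $x_i(a)=w_i$, and $p_i\nmid n$, then $a=2$.

\textup{(2)} If $n$ is odd, then $p\mid n$ and $q\mid n$.
\end{proposition}

With one exception, we use Proposition~\ref{prop:higher} in the following form.

\begin{lemma}\label{lem:criterion}
Let $a\in\Phi$, $i\ne j$, and $K\ge1$. Suppose that $b=2K-a$ differs from $a$ in $\Z/n\Z$, that $a$ or $b$ is a unit, and that $x_h\ge(K-1)w_h$ for $h=i,j$. Put
\[
y_h=Kw_h-x_h,\qquad \Theta_h=\nu_h^{-K}\prod_{l=1}^{K-1}(y_h-lp_h)\qquad(h=i,j).
\]
\begin{enumerate}
\item[(a)] If $y_i>0$ and $y_i+y_j<0$, then $\Theta_i=0$.
\item[(b)] If $y_i>0$ and $y_j>0$, then $\Theta_i+\Theta_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:higher}(2), $f_\kappa=0$ for $1\le\kappa<K$. Hence \eqref{eqn:residue} gives $f_K(z_h)=-y_h\Theta_h/K!$ whenever $y_h>0$. We have $(A_K,B_K)=(-y_i,-y_j)$ and $-n<y_h\le w_h$, so Proposition~\ref{prop:higher}(3) applies in both cases. In case (a) it gives $f_K=0$. In case (b) it gives $f_K=C(y_jz-y_i(1-z))$ for some $C$. Evaluating at $0$ and $1$, we find that $\Theta_i=K!\,C=-\Theta_j$.
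\end{proof}

The case $K=1$ recovers the Mirzakhani--Wright obstruction. Both parts of the next lemma are due to Larsen, Norton, and Zykoski \cite[Proposition 2.1 and \S5]{LNZ}.

\begin{lemma}\label{lem:first}
If $a\in\Phi$ is a unit and $x_h<w_h$ for two values of $h$, then $2a\equiv2\pmod n$. Moreover, $\gcd(p,q)=1$.
\end{lemma}

\begin{proof}
If $2a\not\equiv2$, then Lemma~\ref{lem:criterion}(b) with $K=1$ gives $1/\nu_i+1/\nu_j=0$ for some $i\neq j$. This is false, because $-(\nu_i+\nu_j)$ is the third $\nu_h$. Next, $g=\gcd(p,q)$ is a unit modulo $n$, and $a=g^{-1}$ lies in $\Phi$ with $x_1=p/g$ and $x_2=q/g$. Hence $2g\equiv2\pmod n$. Since $g<n/2$, we get $g=1$.
\end{proof}

\begin{example}
For the triangle $(3,4,13)$ we have $n=20$ and $(w_1,w_2,w_3)=(6,8,6)$. The units in $\Phi$ are $1,7,11,17$, and none of them violates Lemma~\ref{lem:first}. However, $a=7$ has $(x_1,x_2,x_3)=(1,8,11)$, and $K=2$ gives $\Theta_2+\Theta_3=\frac14-\frac{12}{49}\ne0$. So $(3,4,13)$ is not a lattice triangle.
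\end{example}

\section{Notation and preliminary lemmas}\label{sec:prelim}

Fix an ordering $(i,j,k)$ of the vertices. By the Schwarz--Christoffel formula (see \cite[\S6]{MW}), $X=X_T$ is the compact Riemann surface of
\[
Y^n=z^{p_i}(1-z)^{p_j},
\]
with $z=0,1,\infty$ corresponding to the vertices $i,j,k$. We call the points above these three values \emph{corners}, and write $X^\circ$ for their complement. Let $\zeta=\exp(2\pi\sqrt{-1}/n)$ and $\tau(z,Y)=(z,\zeta Y)$. A function, form, or cohomology class has \emph{character} $c\in\Z/n\Z$ if $\tau^*$ multiplies it by $\zeta^c$.

Let $I\subset X$ be the arc on which $0<z<1$ and $Y>0$. If $A\equiv cp_i$ and $B\equiv cp_j\pmod n$, then $z^{A/n}(1-z)^{B/n}$ denotes the branch that is positive on $I$. It is a meromorphic function on $X$ of character $c$. Put
\[
\Omega(A,B)=z^{A/n}(1-z)^{B/n}\frac{dz}{nz(1-z)}.
\]
After rotating and scaling, $\omega=\Omega(p_i,p_j)$. A corner above vertex $h$ has cone angle $2\pi e_h$, where $e_h=p_h/\gcd(p_h,n)$. It is therefore a zero of $\omega$ if and only if $p_h\nmid n$. In particular, the corners above vertex $3$ are zeros.

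At a corner above $0$, $1$, or $\infty$, let $s$ denote $z$, $1-z$, or $1/z$, respectively. A function $Cs^{N/n}+\cdots$, or a form $(Cs^{N/n}+\cdots)\,ds/s$, with $C\ne0$ is said to have \emph{order} $N$. A function is holomorphic when its order is nonnegative, and a form is holomorphic when its order is positive. If a germ at a corner above vertex $h$ has character $c$ under the stabilizer of that corner, then every $N$ occurring in its expansion satisfies
\begin{equation}\label{eqn:congruence}
N\equiv cp_h\pmod n.
\end{equation}

The form $\Omega(A,B)$ has orders $A$, $B$, and $n-A-B$ above $0$, $1$, and $\infty$. Every meromorphic form of the same character is a rational function of $z$ times $\Omega(A,B)$. It follows that there is a nonzero holomorphic form of character $c$ if and only if $c\in\Phi$, and that it is then a multiple of
\[
\omega_c=\Omega(x_i(c),x_j(c)).
\]
Let $H_c\subseteq H^1(X,\C)$ be the space of classes of character $c$. Then $H_c\cap H^{0,1}(X)=0$ unless $-c\in\Phi$. Also, $H_1=\C[\omega]$ and $H_{-1}=\C[\overline\omega]$.

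\begin{lemma}\label{lem:exact}
Suppose that $n\nmid A$ and $n\nmid B$. Let $f$ be a polynomial such that $f(z)\Omega(A,B)$ is exact on $X^\circ$ and holomorphic above $\infty$. If $A+B>0$, then $f=0$. If $-n<A+B\le0$, then $f$ is a constant multiple of $A(1-z)-Bz$.
\end{lemma}

\begin{proof}
By averaging, we may choose a meromorphic primitive $G$ with the same character as the form. By \eqref{eqn:congruence}, $G$ has no constant term above $0$ or $1$, so its orders there are at least $A$ and $B$. Thus $G=z^{A/n}(1-z)^{B/n}g(z)$ for a polynomial $g$. Since $G$ is holomorphic above $\infty$, either $g=0$ or $A+B+n\deg g\le0$. The lemma now follows from
\[
d\big(z^{A/n}(1-z)^{B/n}\big)=\big(A(1-z)-Bz\big)\Omega(A,B).\qedhere
\]
\end{proof}

The Teichm\"uller disk of $(X,\omega)$ consists of the Riemann surfaces on which $\omega+t\overline\omega$ is holomorphic, for $|t|<1$. They have the same underlying surface, so we identify their cohomology groups. We use the following known consequences of the lattice property.

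\begin{theorem}\label{thm:known}
Let $(X,\omega)$ be a Veech surface.
\begin{enumerate}
\item \textup{(M\"oller \cite[Proposition 2.4]{Mo1})} Each Galois conjugate of the plane $\C[\omega]\oplus\C[\overline\omega]$ is a sub-Hodge structure of $H^1(X',\C)$ for every $X'$ in the Teichm\"uller disk.
\item \textup{(M\"oller \cite[\S3]{Mo2})} Let $\mathbb W$ be the sum of these conjugates. The difference of any two zeros of $\omega$ is a torsion section of the family of quotients of the Jacobians determined by $\mathbb W$. Equivalently, for each path $\gamma$ joining two zeros there is $\gamma'\in H_1(X,\Q)$ such that $\int_\gamma\phi=\int_{\gamma'}\phi$ for every $X'$ in the disk and every holomorphic form $\phi$ on $X'$ with $[\phi]\in\mathbb W$.
\item \textup{(Veech \cite{Veech})} The moduli of any two parallel maximal cylinders in $X$ have rational ratio.
\end{enumerate}
\end{theorem}

Here the modulus of a cylinder is its height divided by its circumference, and a maximal cylinder is one with a zero of $\omega$ on each boundary. In our case, the conjugates in (1) are the planes $H_c\oplus H_{-c}$ with $c$ a unit.

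Finally, we record two arithmetic facts.

\begin{lemma}\label{lem:units}
For each $h$ there is a unit $a$ with $x_h(a)=\gcd(p_h,n)$. If an odd prime $\ell$ divides $p_h$ and $n$, then there is a unit $c$ with $cp_h\equiv p_h$ and $2c\not\equiv2\pmod n$.
\end{lemma}

\begin{proof}
The first claim holds because units modulo $n/\gcd(p_h,n)$ lift to units modulo $n$. For the second, the numbers $1+ln/\ell$ with $1\le l<\ell$ are coprime to $n/\ell$, and at most one of them is divisible by $\ell$. Any of the others will do.
\end{proof}

\begin{lemma}\label{lem:sines}
Let $\gamma_1,\gamma_2\in(0,\pi/2)$ and $\gamma_3,\gamma_4\in(0,\pi)$ be rational multiples of $\pi$. If
\[
\frac{\sin\gamma_1\sin\gamma_2}{\sin\gamma_3\sin\gamma_4}
\]
is a rational number greater than $1$, then $\gamma_1=\gamma_2\in\{\pi/4,\pi/3\}$.
\end{lemma}

\begin{proof}
Let $\ell$ be a prime dividing the numerator of this rational number, and extend the $\ell$-adic valuation to $\overline\Q$, with $\operatorname{val}(\ell)=1$. Suppose that $\gamma/\pi\in(0,1)$ has denominator $d$. Up to a root of unity, $2\sin\gamma$ equals $1-\zeta_d$ for a primitive $d$th root of unity $\zeta_d$. So $\operatorname{val}(2\sin\gamma)$ is $1/\varphi(d)$ if $d$ is a power of $\ell$, and is $0$ otherwise. It follows that $\operatorname{val}(2\sin\gamma_1)+\operatorname{val}(2\sin\gamma_2)\ge1$. The denominators of $\gamma_1/\pi$ and $\gamma_2/\pi$ are at least $3$, so both must be powers of $\ell$ with $\varphi(d)=2$. Hence both equal $3$ or both equal $4$.
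\end{proof}

\section{Proofs of Propositions~\texorpdfstring{\ref{prop:higher} and \ref{prop:torsion}}{2.1 and 2.2}}\label{sec:proofs}

Fix $a\in\Phi$ and an ordering $(i,j,k)$. We deform $\omega_a$ along the Teichm\"uller disk. The idea is to replace $\overline\omega$ by a cohomologous meromorphic form, which makes every Taylor coefficient of the deformation meromorphic on $X$.

\subsection{A meromorphic substitute for \texorpdfstring{$\overline\omega$}{the conjugate form}}

Let $\eta=\Omega(\nu_i,\nu_j)$. This form has character $-1$, so it has no residues by \eqref{eqn:congruence}. Its order above $\infty$ is $n+\nu_k>0$. Since $0<|\nu_i+\nu_j|<n$, Lemma~\ref{lem:exact} shows that $\eta$ is not exact. As $H_{-1}=\C[\overline\omega]$, there are a constant $\lambda\ne0$ and a smooth function $E$ on $X^\circ$ of character $-1$ such that
\[
dE=\lambda\overline\omega-\eta.
\]

Near a corner, let $u$ and $v$ be the primitives of $\omega$ and $\eta$ without constant term. The constant $E-(\lambda\overline u-v)$ has character $-1$ under the stabilizer of the corner, which is nontrivial. Therefore
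\begin{equation}\label{eqn:E}
E=\lambda\overline u-v\qquad\text{near each corner.}
\end{equation}
At the endpoint of $I$ above vertex $h\in\{i,j\}$, termwise integration gives
\begin{equation}\label{eqn:vu}
\frac vu=\frac{p_h}{\nu_h}\,s^{-w_h/n}\,(1+O(s)).
\end{equation}
Above vertex $k$, the function $v/u$ has order $n+\nu_k-p_k=n-w_k>0$.

For small $t\in\C$, let $X_t$ be the surface in the Teichm\"uller disk on which $\omega+t\lambda\overline\omega$ is holomorphic. If $u$ is a local primitive of $\omega$, then $u_t=u+t\lambda\overline u$ is a flat coordinate on $X_t$. At a corner above vertex $h$, a holomorphic coordinate is $\xi=u_t^{1/e_h}$. The charts $(t,u_t)$ and $(t,\xi)$ make $\{X_t\}$ a holomorphic family.

For $x\in X^\circ$, let $\iota_t(x)\in X_t$ be obtained by translating $x$ by $-tE(x)$ in the coordinate $u_t$. On any compact subset of $X^\circ$, this map is defined for small $t$ and is homotopic to the inclusion. We have
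\[
u_t\circ\iota_t=u+t(\lambda\overline u-E),
\]
and $\lambda\overline u-E$ is a local primitive of $\eta$. Hence $\iota_t(x)$ is holomorphic in $(t,x)$. Near a corner, \eqref{eqn:E} gives
\begin{equation}\label{eqn:xi}
\xi\circ\iota_t=u^{1/e_h}(1+tv/u)^{1/e_h}.
\end{equation}
Finally, $\tau$ maps $X_t$ biholomorphically to $X_{\zeta^2t}$ and multiplies the flat coordinates by $\zeta$. Since $E$ has character $-1$, we have $\tau\circ\iota_t=\iota_{\zeta^2t}\circ\tau$.

\subsection{The Taylor coefficients}

For small $t$, the space $H^{1,0}(X_t)$ is complementary to $H^{0,1}(X)$. So there is a unique holomorphic form $\phi_t$ on $X_t$ with
\[
[\phi_t]\in[\omega_a]+H^{0,1}(X),
\]
and it depends holomorphically on $t$. By uniqueness, $\tau^*\phi_{\zeta^2t}=\zeta^a\phi_t$. Expand
\[
\iota_t^*\phi_t=\sum_{\kappa\ge0}t^\kappa\psi_\kappa.
\]
Each $\psi_\kappa$ is a holomorphic form on $X^\circ$ of character $a-2\kappa$, and $\psi_0=\omega_a$. The periods of $\psi_\kappa$ are those of the coefficient of $t^\kappa$ in $[\phi_t]$. We denote this coefficient by $[\psi_\kappa]$, so that
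\begin{equation}\label{eqn:class}
[\psi_\kappa]\in H_{a-2\kappa}\cap H^{0,1}(X)\qquad(\kappa\ge1).
\end{equation}

Near a corner $Z$ above vertex $h$, write $\phi_t=d\sum_{l\ge0}t^lF_l(\xi)$, where each $F_l$ is holomorphic and $F_l(0)=0$. By \eqref{eqn:xi}, we have $\psi_\kappa=d\Psi^Z_\kappa$ near $Z$, where
\begin{equation}\label{eqn:Psi}
\sum_{\kappa\ge0}t^\kappa\Psi^Z_\kappa=\sum_{l\ge0}t^lF_l\big(u^{1/e_h}(1+tv/u)^{1/e_h}\big).
\end{equation}

\begin{lemma}\label{lem:orders}
The function $\Psi^Z_\kappa$ is meromorphic at $Z$. Its order is at least $x_h-\kappa w_h$ if $h\in\{i,j\}$, and is positive if $h=k$.
\end{lemma}

\begin{proof}
An element of the stabilizer of $Z$ multiplies $\xi$ by a root of unity that does not depend on $t$. The equivariance of $\phi_t$ therefore shows that $F_l(u^{1/e_h})$ has character $a-2l$ under the stabilizer. If $F_l\neq0$, its order is positive, and is congruent to $x_h-lw_h$ modulo $n$ by \eqref{eqn:congruence}. Since $x_h-lw_h<n$, the order is at least $x_h-lw_h$.

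By Taylor's formula, $\Psi^Z_\kappa$ is a finite linear combination of the functions
\[
u^{g/e_h}F_l^{(g)}(u^{1/e_h})\,(v/u)^{\kappa-l}\qquad(0\le l\le\kappa,\ 0\le g\le\kappa-l).
\]
The order of $u^{g/e_h}F_l^{(g)}(u^{1/e_h})$ is at least that of $F_l(u^{1/e_h})$. The order of $v/u$ is $-w_h$ if $h\in\{i,j\}$, and is positive if $h=k$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:higher}]
By Lemma~\ref{lem:orders}, $\psi_\kappa$ is holomorphic above $\infty$, and
\[
\psi_\kappa=f_\kappa(z)\,\Omega(A_\kappa,B_\kappa)
\]
for a polynomial $f_\kappa$, with $f_0=1$.

(1) Work at the endpoint of $I$ above vertex $h$. The number $e_hy/p_h=y/\gcd(p_h,n)$ is a positive integer, so $\xi^{e_hy/p_h}\phi_t$ is holomorphic near this corner of $X_t$. Its pullback under $\iota_t$ therefore has integral zero around a small loop encircling the corner. Taking the coefficient of $t^K$ and using \eqref{eqn:xi}, we see that
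\[
\sum_{\kappa=0}^K\binom{y/p_h}{K-\kappa}u^{y/p_h}\Big(\frac vu\Big)^{K-\kappa}\psi_\kappa
\]
has residue zero. Each term has order at least $y-(K-\kappa)w_h+(x_h-\kappa w_h)=0$, so only the leading coefficients contribute to the residue. By \eqref{eqn:vu}, the residue is a nonzero constant times the left side of \eqref{eqn:residue}.

(2) If $A_\kappa,B_\kappa\ge0$, then every $\Psi_\kappa^Z$ is holomorphic, so $\psi_\kappa$ is holomorphic on $X$. By \eqref{eqn:class}, it vanishes.

(3) By Lemma~\ref{lem:exact}, it suffices to show that $[\psi_\kappa]=0$. This class lies in $H_{-b}\cap H^{0,1}(X)$, which is zero if $b\notin\Phi$. Suppose then that $b\in\Phi$, that $a\ne b$, and that some $c\in\{a,b\}$ is a unit. Since $a$ and $b$ both lie in $\Phi$, we also have $a\ne-b$. The symplectic complement of $H_c\oplus H_{-c}$ is the sum of the other eigenspaces. By Theorem~\ref{thm:known}(1), the splitting
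\[
H^1(X,\C)=(H_c\oplus H_{-c})\oplus\bigoplus_{c'\ne\pm c}H_{c'}
\]
respects the Hodge decomposition of $X_t$ for every $t$, including $t=0$. One summand contains $H_a$, and the other contains $H_{-b}$. The projection of $[\phi_t]$ to the summand containing $H_a$ lies in both $H^{1,0}(X_t)$ and $[\omega_a]+H^{0,1}(X)$. By uniqueness, it equals $[\phi_t]$. Hence $[\phi_t]$ has no component in $H_{-b}$, and $[\psi_\kappa]=0$.
\end{proof}

\subsection{Relative periods}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Let $a\in\Phi$ be a unit with $x_i=w_i$. Since the $x_h$ and the $w_h$ have the same sum, we can choose $j\ne i$ with $x_j\ge w_j$. Then $\psi_1=0$ by Proposition~\ref{prop:higher}(2), so $\Psi_1^Z$ is a constant $\sigma(Z)$ at each corner $Z$. By \eqref{eqn:Psi},
\[
\Psi_1^Z=F_1(u^{1/e_h})+v\,\omega_a/\omega,
\]
and so $\sigma(Z)$ is the value of $v\,\omega_a/\omega$ at $Z$. Consequently $\sigma(\tau Z)=\zeta^{a-2}\sigma(Z)$. Moreover, $\sigma$ vanishes above vertex $k$. Above a vertex $h\in\{i,j\}$, the function $v\,\omega_a/\omega$ has order exactly $x_h-w_h$, so $\sigma\neq0$ there if $x_h=w_h$.

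Let $\gamma$ be a path from a zero $Z$ of $\omega$ to a zero $Z'$, with interior in $X^\circ$. Choose $x$ and $x'$ on $\gamma$ near $Z$ and $Z'$. Then
\[
\int_\gamma\phi_t=\sum_{\kappa\ge0}t^\kappa\Big(\Psi^Z_\kappa(x)+\int_x^{x'}\psi_\kappa-\Psi^{Z'}_\kappa(x')\Big),
\]
and the coefficient of $t$ is $\sigma(Z)-\sigma(Z')$. The projection argument above shows that $[\phi_t]\in H_a\oplus H_{-a}\subseteq\mathbb W$. By Theorem~\ref{thm:known}(2), the coefficient of $t$ also equals $\int_{\gamma'}[\psi_1]=0$. Hence $\sigma$ is constant on the set of zeros of $\omega$.

If $p_i\nmid n$, then a corner $Z$ above vertex $i$ is a zero with $\sigma(Z)\ne0$. From $\sigma(\tau Z)=\sigma(Z)$ we get $a=2$, which proves (1). If $n$ is odd, take $a=2$ and $(i,j,k)=(1,2,3)$, so that $x_h=w_h$ for all $h$. Then $\sigma$ vanishes at the zeros above vertex $3$, but not at the corners above vertices $1$ and $2$. These corners are therefore not zeros, which proves (2).
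\end{proof}

\section{Proof of Theorem~\texorpdfstring{\ref{thm:main}}{1.1}}

By Lemma~\ref{lem:first}, we have $\gcd(p,q)=1$. If $p=q$, then $T=(1,1,n-2)$. Throughout this section, we therefore assume that $p<q$.

\subsection{The second-order obstruction}

Since $w_1<w_2$, the least of $w_1,w_2,w_3$ is $w_1$ or $w_3$. The next lemma is the key step, because its hypothesis involves only one inequality.

\begin{lemma}\label{lem:key}
Let $k\in\{1,3\}$ satisfy $w_k=\min(w_1,w_2,w_3)$, and let $a$ be a unit with $x_k(a)\le w_k$. Then $a\in\Phi$. If $x_k(a)<w_k$, then $2a\equiv2\pmod n$.
\end{lemma}

\begin{proof}
Let $i$ and $j=2$ be the other two vertices. Suppose that $a\notin\Phi$. Then $-a\in\Phi$, and
\[
x_i(-a)+x_j(-a)=x_k(a)\le w_k\le n/3.
\]
Hence $x_h(-a)<w_h$ for $h=i,j$, and Lemma~\ref{lem:first} gives $-2a\equiv2$. Thus $2x_h(-a)\equiv w_h\pmod n$ for $h=i,j$. Both sides lie in $(0,n)$, so they are equal. This gives $w_i+w_j\le2w_k$, contrary to $w_2>w_k$. So $a\in\Phi$.

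Now suppose that $x_k<w_k$ and $2a\not\equiv2$. By Lemma~\ref{lem:first}, the integers $d_h=x_h-w_h$ for $h=i,j$ are nonnegative. They satisfy
\begin{equation}\label{eqn:dsum}
0<d_i+d_j=w_k-x_k<w_k\le n/3.
\end{equation}
If $2a\equiv4$, then $2d_i\equiv2d_j\equiv0\pmod n$, which \eqref{eqn:dsum} rules out. So Lemma~\ref{lem:criterion}(b) applies with $K=2$ and $y_h=w_h-d_h>0$. Since $y_h-p_h=-(\nu_h+d_h)$ and $\nu_2=-q$, it gives
\[
\frac{d_i+\nu_i}{\nu_i^2}+\frac{d_2-q}{q^2}=0.
\]
Now $\nu_i\in\{-p,p+q\}$ is coprime to $q$, so $q^2$ divides $d_2-q$. As $0\le d_2<2q$ and $q\ge2$, we obtain $d_2=q$, and then $d_i=-\nu_i$. If $i=3$, this makes $d_i$ negative. If $i=1$, it gives $d_i+d_j=p+q>w_1\ge w_k$. Both are contradictions.
\end{proof}

\begin{proposition}\label{prop:reduction}
One of the following holds.
\begin{enumerate}
\item[(i)] $p=1$; or $p=2$ and $n$ is even; or $p=4$ and $n\equiv4\pmod8$.
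\item[(ii)] $p\ge2$, $4\mid n$, and $r=n/2+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (i) fails, so that $p\geq2$. As in \cite[\S3]{LNZ}, there is a unit $a$ with $x_1(a)<w_1$ and $2a\not\equiv2$. Indeed, if $p\nmid n$, take $a$ with $x_1(a)=\gcd(p,n)<p$. Then $2x_1\not\equiv2p$, so $2a\not\equiv2$. If $p\mid n$ and $p$ has an odd prime factor, take the unit $c$ of Lemma~\ref{lem:units}. In the remaining case, $4\mid p$ and $8\mid n$, and we take $a=1+n/4$. By Lemma~\ref{lem:key}, we must therefore have $w_3<w_1$.

Let $g=\gcd(r,n)$, which divides $w_3=2r-n$. Let $S$ be the set of units $a$ with $x_3(a)=g$. By Lemmas~\ref{lem:units} and \ref{lem:key}, $S$ is a nonempty subset of $\Phi$. If $S$ has only one element and $g$ is odd, then $g=1$, since otherwise we could multiply that element by the unit $c$ of Lemma~\ref{lem:units}.

Suppose first that $g<w_3$. By Lemma~\ref{lem:key}, every $a\in S$ satisfies $2a\equiv2$. Also $1\notin S$, since $g<r$. Hence $n$ is even and $S=\{1+n/2\}$. This element is a unit, so $4\mid n$. It does not fix $r$ modulo $n$, so $r$ is odd and $g=x_3(1+n/2)=r-n/2$. As $g$ is odd, we get $g=1$, and (ii) holds.

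Suppose next that $g=w_3$. Proposition~\ref{prop:torsion}(1) gives $S=\{2\}$. So $n$ is odd and $w_3=g=1$, that is, $n=2p+2q+1$. By Proposition~\ref{prop:torsion}(2), both $p$ and $q$ divide $n$. From $q\mid2p+1$ and $q>p$ we get $q=2p+1$. Then $p\mid6p+3$, so $T=(3,7,11)$. Here $(w_1,w_2,w_3)=(6,14,1)$, and the unit $a=4$ has $(x_1,x_2,x_3)=(12,7,2)$. Apply Lemma~\ref{lem:criterion}(b) with $(i,j)=(1,3)$ and $K=3$, so that $b=2$, $y_1=6$, and $y_3=1$. We find that $\Theta_1=0$ and $\Theta_3=21/100$, a contradiction.
\end{proof}

\subsection{The unit \texorpdfstring{$n/2+1$}{n/2+1}}

When $4\mid n$, the unit $n/2+1$ gives no information in Lemma~\ref{lem:first}. At higher order, however, it can serve as $b$.

\begin{lemma}\label{lem:half}
Suppose that $4\mid n$ and that $r$ is odd. Label the two acute vertices $o$ and $e$ so that $p_o$ is odd and $p_e$ is even. Then $p_o\le n/6$ and $p_e\le n/3$.
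\end{lemma}

\begin{proof}
Put $m=n/2$ and $r'=r-m$, so that $p_o+p_e+r'=m$ and $w_3=2r'$. Take $a=m+3$ and $K=2$. Then $b=m+1$ is a unit different from $a$, and
\[
(ap_o,\ ap_e,\ ar)\equiv(3p_o+m,\ 3p_e,\ 3r')\pmod n.
\]
In both cases below, $y_3=r'$, and so $\Theta_3=-m/\nu_3^2\ne0$.

If $p_o>m/3$, then $(x_o,x_e,x_3)=(3p_o-m,3p_e,3r')$, so $a\in\Phi$. We have $y_e=p_e$, and hence $\Theta_e=0$. This contradicts Lemma~\ref{lem:criterion}(b) with $(i,j)=(e,3)$.

If $p_e>2m/3$, then $(x_o,x_e,x_3)=(3p_o+m,3p_e-n,3r')$, so $a\in\Phi$. We have $y_o=p_o-m$, and hence $y_3+y_o=-p_e<0$. This contradicts Lemma~\ref{lem:criterion}(a) with $(i,j)=(3,o)$.
\end{proof}

\begin{proposition}\label{prop:nearright}
Case \textup{(ii)} of Proposition~\ref{prop:reduction} does not occur.
\end{proposition}

\begin{proof}
Put $m=n/2$, so that $m$ is even and $p+q=m-1$. By Lemma~\ref{lem:half}, the odd integer $m-3p_o$ and the even integer $2m-3p_e$ are nonnegative. Their sum is $3$. If they are $1$ and $2$, then $p_e=2p_o$, so $p_o=1$ by coprimality, contrary to $p\ge2$. So they are $3$ and $0$, which means that
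\[
T=(p,\,2p+2,\,3p+4),\qquad n=6p+6,\qquad p\ge3\text{ odd}.
\]

We apply Proposition~\ref{prop:higher} with $a=m+5$ and $(i,j)=(1,3)$. We have $(x_1,x_2,x_3)=(2p-3,4p+4,5)$, so $a\in\Phi$. Since $w_1=2p$ and $w_3=2$, the values $\kappa=1,2,3$ give, respectively,
\[
(A_\kappa,B_\kappa)=(-3,3),\ (-2p-3,1),\ (-4p-3,-1),\qquad b=m-3,\ m-1,\ m+1.
\]
Here $m-3\notin\Phi$, because $(m-3)q\equiv0\pmod n$. The elements $m\pm1$ are units different from $a$. By Proposition~\ref{prop:higher}(3), there are constants $C_\kappa$ such that
\[
f_\kappa(0)=C_\kappa A_\kappa,\qquad f_\kappa(1)=-C_\kappa B_\kappa\qquad(\kappa=1,2,3).
\]
Use \eqref{eqn:residue} with $h=1$ and $K=1,2,3$, where $p_1/\nu_1=-1$ and $y=-A_K$. After division by $y$, these three identities read
\begin{align*}
C_1&=-\frac1p,\\
C_2&=\frac{p+3}{2p^2}+\frac3pC_1=\frac{p-3}{2p^2},\\
C_3&=-\frac{(p+1)(2p+3)}{2p^3}-\frac{9(p+1)}{2p^2}C_1+\frac{2p+3}{p}C_2=\frac{p-3}{2p^3}.
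\end{align*}
Now use \eqref{eqn:residue} with $h=3$ and $K=3$, where $y=1$, $r=3p+4$, and $\nu_3=3p+2$. It gives
\[
0=\frac{(r-1)(2r-1)}{6\nu_3^3}+\frac{3(r-1)}{2\nu_3^2}C_1-\frac{C_2}{\nu_3}+C_3
=\frac{(p+1)^2(3p^3-4p^2-20p-12)}{p^3(3p+2)^3}.
\]
The cubic factor is odd, because $p$ is odd. This is a contradiction.
\end{proof}

\subsection{Parallel cylinders}

In case (i) of Proposition~\ref{prop:reduction}, we have $p\mid n$. This makes it possible to find explicit cylinders. Put $\alpha=p\pi/n$ and $\beta=q\pi/n$. Call a pair $(J,\theta)$, with $J$ a positive integer, \emph{admissible} if
\[
\theta\in\alpha\Z,\qquad 2J\beta\in\alpha\Z,\qquad (J-1)\beta<\theta\le J\beta,\qquad (J+1)\beta\le\pi,
\]
and it is of one of the following two kinds. It is of the \emph{first kind} if $\theta+\beta\le\pi/2$ or $q\mid n$. It is of the \emph{second kind} if it is not of the first kind and $J=1$. Put $\delta=J\beta-\theta\in[0,\beta)$, and define
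\[
\mu(J,\theta)=\begin{cases}\sin(\beta-\delta)/\cos\delta&\text{for the first kind},\\ 1/(2\sin\beta)&\text{for the second kind}.\end{cases}
\]

\begin{lemma}\label{lem:cylinders}
Suppose that $p\mid n$. If $(J_1,\theta_1)$ and $(J_2,\theta_2)$ are admissible and $\theta_1-\theta_2\in\frac{2\pi}n\Z$, then $\mu(J_2,\theta_2)/\mu(J_1,\theta_1)$ is rational.
\end{lemma}

\begin{proof}
Let $P,Q,R$ be the vertices $1,2,3$ of $T$. Each copy of the side $PQ$ in $X$ is a diagonal of a kite made of two copies of $T$. Scale $X$ so that the other diagonal, which joins copies of $R$, has length $1$. Then
\[
\rho:=|QR|=\frac1{2\sin\beta},\qquad D:=|PQ|=\frac{\cot\alpha+\cot\beta}2.
\]
The diagonals of length $1$ cut $X$ into \emph{$P$-polygons} and \emph{$Q$-polygons}. These are fans of isosceles triangles, with apex angles $2\alpha$ and $2\beta$, about the corners above $P$ and $Q$. Their vertices are zeros of $\omega$. Since $p\mid n$, each $P$-polygon is a regular convex $(n/p)$-gon in the plane. The $Q$-polygons are regular convex polygons if $q\mid n$, and otherwise their centers are zeros of $\omega$.

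Let $(J,\theta)$ be admissible, and put $\theta'=2J\beta-\theta=\theta+2\delta$. Develop $J+1$ consecutive triangles of a $Q$-polygon into the plane. Place the center at the origin, and the vertices $V_0,\dots,V_{J+1}$ on the circle of radius $\rho$, with $V_l$ at polar angle $(2l-1)\beta-\theta$. The midpoints of $V_0V_1$ and $V_JV_{J+1}$ have polar angles $-\theta$ and $\theta'$. Admissibility gives
\[
|\beta-\theta|\le\theta'-\beta<\theta+\beta\le\theta'+\beta\le2\pi-(\theta+\beta).
\]
Therefore $V_0$ has abscissa $t_-=\rho\cos(\theta+\beta)$, and $V_J$ has abscissa $t_+=\rho\cos(\theta'-\beta)>t_-$. Moreover, $V_1,\dots,V_J$ have abscissas at least $t_+$, while $V_{J+1}$ has abscissa at most $t_-$.

For a pair of the first kind, each vertical line with abscissa in $(t_-,t_+)$ crosses the $Q$-polygon from $V_0V_1$ up to $V_JV_{J+1}$ without meeting a zero. Indeed, either $t_-\ge0$ and the line passes to the right of the center, or the polygon is a convex plane polygon. These segments fill a strip of width
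\[
t_+-t_-=2\rho\sin(J\beta)\sin(\beta-\delta).
\]
For a pair of the second kind, $t_-<0<t_+$, and we use the abscissas in $(0,t_+)$. This strip has width $\rho\cos\delta$. In both cases, each boundary line of the strip contains a zero of $\omega$, namely $V_0$ or the center on the left, and $V_J$ on the right.

The $P$-polygons attached along $V_0V_1$ and $V_JV_{J+1}$ have their centers at distance $D$ from the origin, at polar angles $-\theta$ and $\theta'$. Both $\theta$ and $\theta'$ are multiples of $\alpha$ in $(0,\pi)$. So the horizontal line through each of these centers is an axis of symmetry of its polygon, and the attaching side does not cross that axis. Hence our vertical segments extend inside the two $P$-polygons until they meet these axes. The extended segments have length
\[
D(\sin\theta+\sin\theta')=2D\sin(J\beta)\cos\delta.
\]
The symmetries of a $P$-polygon extend to elements of the dihedral group of order $2n$ that acts on the unfolding $X$. An element of this group is determined by its derivative, so the reflections in the two horizontal axes are the same isometry of $X$. Each extended segment and its mirror image thus form a closed geodesic, possibly traversed several times.

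We have found a maximal cylinder whose height is the width of the strip and whose circumference is a rational multiple of $4D\sin(J\beta)\cos\delta$. For both kinds, its modulus is a nonzero rational multiple of $\rho\,\mu(J,\theta)/(2D)$. Its direction is that of a copy of the side $QP$, rotated by $\pi/2+\theta$. We may use the same copy of $QP$ for both of the given pairs. Since $\tau$ rotates directions by $2\pi/n$, a power of $\tau$ then makes the two cylinders parallel. Theorem~\ref{thm:known}(3) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\texorpdfstring{\ref{thm:main}}{1.1}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The triangles \eqref{eqn:list} are lattice triangles by \cite{Hooper,Veech,Vorobets,Ward}. Conversely, let $T$ be an obtuse lattice triangle with $p<q$. By Propositions~\ref{prop:reduction} and \ref{prop:nearright}, we are in case (i) of Proposition~\ref{prop:reduction}. We first dispose of two small cases.

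If $(p,q)=(1,2)$, then $n$ is even by Proposition~\ref{prop:torsion}(2), and $T$ appears in \eqref{eqn:list}.

If $p\in\{2,4\}$, then $q$ and $r$ are odd. If $p=4$, then Lemma~\ref{lem:half} gives $q\le n/6$. In particular, if $(p,q)=(4,5)$, then $n=36$ or $n\ge44$. For $T=(4,5,27)$ we have $(w_1,w_2,w_3)=(8,10,18)$, and the unit $a=11$ has $(x_1,x_2,x_3)=(8,19,9)$. With $K=2$ we get $b=29$, $y_1=8$, $y_2=1$, and $\Theta_1+\Theta_2=\frac14-\frac4{25}\ne0$. This contradicts Lemma~\ref{lem:criterion}(b).

Every remaining triangle belongs to a row of the following table. Angles are given in units of $\pi/n$, and $\delta_l=J_l\beta-\theta_l$.
\[
\begin{array}{l|c|c|c}
 &(J_1,\theta_1)&(J_2,\theta_2)&(\beta-\delta_2,\ \delta_1)\\ \hline
p=1,\ q\ge3&(1,1)&(1,3)&(3,\ q-1)\\
p=2,\ q\ge5&(1,2)&(1,4)&(4,\ q-2)\\
p=2,\ q=3&(2,4)&(1,2)&(2,\ 2)\\
p=4,\ 7\le q\le n/6&(2,2q-6)&(2,2q-2)&(q-2,\ 6)\\
p=4,\ q=5,\ n\ge44&(4,16)&(2,8)&(3,\ 4)
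\end{array}
\]
In each row both pairs are admissible, $\delta_1>\delta_2$, and $\theta_1-\theta_2\in\frac{2\pi}{n}\Z$. All the pairs are of the first kind, except possibly $(J_2,\theta_2)$ in the first two rows. For the third row, note that $n$ is even and greater than $10$, so either $7\le n/2$, or $n=12$ and $q\mid n$. By Lemma~\ref{lem:cylinders}, the ratio $\Lambda=\mu(J_2,\theta_2)/\mu(J_1,\theta_1)$ is rational.

Suppose that $(J_2,\theta_2)$ is of the second kind. Then $(J_1,\theta_1)=(1,\alpha)$, so
\[
\Lambda=\frac{\cos(\beta-\alpha)}{2\sin\alpha\sin\beta}=\frac{\sin(\pi/6)\sin(\pi/2-\beta+\alpha)}{\sin\alpha\sin\beta}.
\]
We have $\Lambda>1$, because $\cos(\beta-\alpha)-2\sin\alpha\sin\beta=\cos(\alpha+\beta)>0$. This contradicts Lemma~\ref{lem:sines}.

So both pairs are of the first kind. The function $\sin(\beta-\delta)/\cos\delta=\sin\beta-\cos\beta\tan\delta$ is strictly decreasing in $\delta$, and hence
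\[
\Lambda=\frac{\sin(\beta-\delta_2)\sin(\pi/2-\delta_1)}{\sin(\beta-\delta_1)\sin(\pi/2-\delta_2)}>1.
\]
By Lemma~\ref{lem:sines}, the pair $(\beta-\delta_2,\delta_1)$ equals $(\pi/4,\pi/4)$ or $(\pi/3,\pi/6)$. We compare this with the last column of the table. The last two rows are impossible, because $\beta\le\pi/6$ there. The third row would give $n=8$, whereas $n>10$. The second row would give $q\in\{4,6\}$, whereas $q$ is odd. The first row gives either $n=9$ and $q=5/2$, which is absurd, or $n=12$ and $q=4$. Therefore $T=(1,4,7)$, and the proof is complete.
\end{proof}

\begin{remark}
For $T=(1,4,7)$, the last ratio is
\[
\Lambda=\frac{\sin^2(\pi/4)}{\sin(\pi/12)\cos(\pi/12)}=2,
\]
which agrees with the ratio of moduli found in \cite{Hooper}. This triangle is also the member $p=1$ of the family $(p,2p+2,3p+4)$ in the proof of Proposition~\ref{prop:nearright}. It escapes the third-order obstruction used there because $n/2+5=11$ does not lie in $\Phi$.
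\end{remark}

\section*{Declaration of generative AI and AI-assisted technologies}

This paper was written by an AI language model. The proofs have not been formalized, and none of them depends on a machine computation.

\end{document}
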